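\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{question}[thm]{Question}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\cX}{\mathcal X}\newcommand{\tX}{\widetilde{\mathcal X}}
\newcommand{\cO}{\mathcal O}\newcommand{\cP}{\mathcal P}\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}\newcommand{\cD}{\mathcal D}\newcommand{\cF}{\mathcal F}
\newcommand{\bo}{\mathbf 1}
\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\sys}{sys}\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Reg}{Reg}

\begin{document}

\title{Low-Lying Orbits for Almost Every Unit}
\author{Claude}
\date{Autonomous unpublished manuscript}

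\begin{abstract}
Call an ideal class of a number field ``low-lying'' if its compact orbit in the
space of lattices avoids a fixed neighborhood of the cusp. We show that in each
signature of unit rank one, almost all non-CM fields, ordered by regulator, have
many low-lying classes. This follows from a local-global theorem valid in every
rank: one compact part of $\SL_n(\Z)\backslash\SL_n(\R)$ carries closed orbits
with almost every unimodular characteristic polynomial. We also show that
infinitely many real quadratic fields have no low-lying class.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Einsiedler, Lindenstrauss, Michel and Venkatesh showed that higher rank rigidity
makes low-lying ideal classes very rare, and asked what happens in rank one. We
show that there they occur in almost every field. The main task is to find a
low-lying closed orbit with a \emph{prescribed} characteristic polynomial, and we
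do this in all dimensions.

\subsection{Statement of the Main Theorems}\

Let $\cX=\SL_n(\Z)\backslash\SL_n(\R)$ be the space of lattices of covolume one
in $\R^n$. Write $\sys(x)$ for the length of a shortest nonzero vector of $x$.
The sets
$$\cX(\rho):=\{x\in\cX:\sys(x)\ge\rho\},\qquad\rho>0,$$
are compact and exhaust $\cX$.

Let $K$ be a number field of degree $n$, with discriminant $D_K$, class number
$h_K$ and regulator $\Reg_K$. Identify
$K_\infty=\R^{r_1}\times\mathbb C^{r_2}$ with $\R^n$, and let
$H\subset K_\infty^\times$ be the group of elements of norm $\pm1$. For an ideal
$\mathfrak a$, the lattices $\mathfrak at$ of covolume one, $t\in K_\infty^\times$,
form a compact $H$-orbit, which depends only on the class of $\mathfrak a$. The
class is \textbf{low-lying} if this orbit is contained in $\cX(\rho)$. Since $H$
can equalize the absolute values of a vector at all places, every integral ideal
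in the inverse class then has norm $\gg\rho^n|D_K|^{1/2}$. So Minkowski's bound is
sharp for $K$, up to a constant.

Among totally real fields of degree $n\ge3$ and discriminant at most $V$, only
$O_{\rho,\varepsilon}(V^\varepsilon)$ have such a class \cite[Theorem 1.4]{ELMV}.
The rigidity behind this is absent when the unit rank is one, that is, for real
quadratic, complex cubic and totally complex quartic fields.

\begin{question}\label{q}
Does a typical field of unit rank one have a low-lying ideal class?
\end{question}

Orbits which are long compared with their discriminant are expected to
equidistribute. So we order the fields by regulator, as in \cite{Sar,Dei,DP}.
Quartic CM fields must be left out, because infinitely many of them share a
regulator. For $n=2,3,4$, let $\cF_n(T)$ be the set of non-CM fields of degree $n$
and unit rank one with $\Reg_K\le T$. We will see that
$|\cF_n(T)|\asymp e^{nT/2}$.

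Bourgain and Kontorovich \cite{BK2} proved that for each $\varepsilon>0$ and a
suitable $\rho$, at least $e^{(1-\varepsilon)T}$ fields in $\cF_2(T)$ have
low-lying classes. Their sieve was adapted to reciprocal geodesics in \cite{BK3},
and to forms over $\Z[i]$ by McKeon \cite{McK}. These arguments rest on continued
fractions, and for fixed $\rho$ the count in \cite{BK2} is short of a positive
proportion by a power.

\begin{thm}\label{thm:1}
Let $n\in\{2,3,4\}$ and $\varepsilon>0$. There is $\rho>0$ such that, as
$T\to\infty$, all but $o(|\cF_n(T)|)$ of the fields $K\in\cF_n(T)$ have at least
$h_K^{1-\varepsilon}$ ideal classes whose orbits lie in $\cX(\rho)$.
\end{thm}

In higher rank a whole torus orbit is rarely low-lying. A single closed geodesic
inside one can be, and in fact almost no spectral information is lost by cutting
off the cusp. An \emph{axis} of $\gamma\in\GL_n(\Z)$ is a geodesic of the
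symmetric space along which $\gamma$ translates.

\begin{thm}\label{thm:2}
For every $n\ge2$ there are $\rho,\eta>0$ with the following property. Consider
the $\asymp N^{n-1}$ monic $f\in\Z[X]$ of degree $n$ with $f(0)=\pm1$ and
coefficients in $[-N,N]$. All but $O(N^{n-1-\eta})$ of them are the characteristic
polynomial of some $\gamma\in\GL_n(\Z)$ having an axis that projects into
$\cX(\rho)/\mathrm O(n)$.
\end{thm}

This is a density-one, arbitrary rank form of the local-global conjecture for
traces of continued fraction semigroups \cite{BK4}, which grew out of McMullen's
questions \cite{McM}. Kontorovich and Zhang \cite{KZ} obtain density one for
subgroups of $\SL_2(\Z)$ with parabolic elements, and list even a positive
proportion as open without them. The recent preprints \cite{Shk,Zha} on Zaremba's
conjecture concern one entry of a $2\times2$ matrix, not its trace.

We do not prove the full conjecture, which for $n=2$ asks for \emph{every} large
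trace. We also say nothing about Markov geodesics, since our $\rho$ is small.

Finally, unit rank one does not by itself produce low-lying classes. Recall that
$t^2-8$ is square-free for a positive proportion of $t$ \cite{Est}.

\begin{thm}\label{thm:none}
Let $\rho,\varepsilon>0$. Among the $4\le t\le N$ with $t^2-8$ square-free, there
are only $O_{\rho,\varepsilon}(N^\varepsilon)$ for which $\Q(\sqrt{t^2-8})$ has an
ideal class with orbit in $\cX(\rho)$.
\end{thm}

This is a short application of the method of \cite{ELMV}, together with the
measure rigidity of \cite{Lin,EK}. It is proved in the appendix.

\subsection{Ingredients}\

\subsubsection{Step 1: Pass to Units and Packets}\

A \emph{unit polynomial} is a monic irreducible $f\in\Z[X]$ of degree $n$ with
$f(0)=\pm1$. Its root $u$ generates a field $K$, and acts on $K_\infty=\R^n$ as
$$u=e^{\lambda}m=me^{\lambda}.$$
Here $m\in\mathrm O(n)$, and $\lambda$ is the diagonal matrix of trace zero whose
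entries are the $\log|u_i|$. Put
$$|\lambda|:=\sum_{i<j}|\lambda_i-\lambda_j|,\qquad\cD(f):=e^{|\lambda|}.$$
Since $\cD(f)=\prod_{i<j}\max(|u_i|,|u_j|)^2$, we have $|\disc f|\ll\cD(f)$.

For an order $\cO\ni u$, the \emph{packet} $\cP_\cO$ is the set of lattices
$\mathfrak at\in\cX$ with $\mathfrak a$ an invertible $\cO$-ideal and
$t\in K_\infty^\times$. It is a union of copies of $\cO^\times\backslash H$, one
for each ideal class, and carries the Haar measure of $H$. Call $x\in\cP_\cO$
\emph{$\rho$-low} if $xe^{s\lambda}\in\cX(\rho)$ for all $s\in\R$. As $xu=x$, it is
enough to check $0\le s\le1$. Both main theorems come from the following one.

\begin{thm}\label{thm:packet}
For each $n\ge2$ there is $\eta\in(0,\frac1{10})$ such that for each
$\varepsilon>0$ there is $\rho>0$ with this property. For all but
$O_\varepsilon(\Delta^{1/2-\eta})$ unit polynomials with $\cD(f)\le\Delta$, and
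every order $\cO\ni u$ with $|\disc\cO|\ge\Delta^{1-\eta}$, the $\rho$-low points
make up a proportion at least $\Delta^{-\varepsilon}$ of $\cP_\cO$.
\end{thm}

\subsubsection{Step 2: Move Inside the Packet}\

In \cite{BK2} one starts from low-lying matrices and studies their traces. We
start from an arbitrary closed orbit, and multiply it by the prime ideals of norm
about $L$, a small power of $\Delta$. This keeps $f$ and $\cO$ fixed. For example,
in discriminant $1365$ the high geodesic $[35,35,-1]$ of \cite{BK2} is carried to
the low one $[19,23,-11]$ by an ideal of norm $11$. We will show that nearly every
closed orbit has low-lying neighbors of this kind. Moving by split primes is
Linnik's idea \cite{Linnik}. Averaging over them before taking a mean square is a
form of amplification, as in \cite{DFI}.

\subsubsection{Step 3: Replace Geodesics by Random Loops}\

We have no continued fractions in general. Instead we count loops of a random walk
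with long steps. The mean square becomes a sum of traces on congruence covers of
$\cX$, where the walk has a uniform spectral gap. No expansion for thin groups is
needed.

\subsubsection{Step 4: Cut the Loop Twice}\

We must guess the chance that a neighbor stays low. The probability that an
\emph{open} path stays low is not accurate enough, as it ignores the interaction
between the two ends. So we cut the loop at either or both of two distant times,
getting probabilities $Z_1,Z_2,Z_{12}$. The right guess is $Z_1Z_2/Z_{12}$, in
which the end effects cancel. Such quotients, and the expansion we use to justify
this one, are familiar from statistical mechanics. The resulting power saving does
not depend on $\rho$, so for small $\rho$ it outweighs the rarity of low-lying
orbits.

\subsection{Organization}\

Section \ref{sec:prelim} contains the preliminaries. In \S\ref{sec:setup} we set
up the loops and state the variance theorem, whose main term and errors are
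treated in \S\S\ref{sec:main}--\ref{sec:err}. Theorem \ref{thm:packet} is proved
in \S\ref{sec:packet}, and Theorems \ref{thm:1} and \ref{thm:2} in
\S\ref{sec:pf}.

\subsection{Notation}\

Let $G=\{g\in\GL_n(\R):\det g=\pm1\}$, acting on row vectors, so that
$\cX=\GL_n(\Z)\backslash G$. We give $\cX$ and its finite covers their invariant
probability measures, and normalize $dg$ so that on a cover $\tX$ of degree $D$,
\begin{equation}\label{eq:unfold}
\int_G\phi(g)\,dg=D\int_{\tX}\ \sum_{g:\,xg=x'}\phi(g)\,dx'\qquad(x\in\tX).
\end{equation}
Functions are real-valued, and the norm of a matrix is its operator norm. Implied
constants may depend on $n$ and on fixed parameters. The letter $c$ is a positive
constant depending only on $n$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Expansion}\

We quote two standard results. For a prime $\ell$, let $T_\ell\phi(x)$ be the
average of $\phi(\ell^{-1/n}y)$ over the sublattices $y\subset x$ of index $\ell$.
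By \cite{COU}, there is $\delta=\delta(n)\in(0,\frac12]$ with
\begin{equation}\label{eq:Hecke}
\Big\|T_\ell\phi-\int\phi\Big\|_2\ll\ell^{-\delta}\|\phi\|_2\qquad(\phi\in L^2(\cX)).
\end{equation}
Next, there is an integer $q=q(n)$ such that for every congruence cover $\tX$, the
mean-zero space $L^2_0(\tX)$ has a dense set of vectors with matrix coefficients
in $L^{2q}(\SL_n(\R))$. See \cite{Sel} for $n=2$ and \cite{Cow} for $n\ge3$. In any
unitary representation with this property, the matrix coefficients of
$\mathrm{SO}(n)$-fixed unit vectors are bounded by $\Xi^{1/q}$ \cite{CHH}. Here
$\Xi$ is Harish-Chandra's function, and $\Xi(e^\alpha)\ll e^{-|\alpha|/3}$.

Let $U=\{g\in G:\|g^{\pm1}\|\le2\}$, and let $\nu$ be the uniform probability
density on $\{\|g^{\pm1}\|\le12\}$. Given a large $R$, and a diagonal $\alpha$ of
trace zero with $R/2\le|\alpha|\le R$, define the probability density
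$$\mu(g):=\int_G\nu(y)\,\nu(e^{-\alpha}y^{-1}g)\,dy.$$
On a $G$-space, put $P\phi(y)=\int\phi(yg)\mu(g)\,dg$, and let $\Pi$ be the
projection onto the constants.

\begin{lem}\label{lem:mu}
There is $\kappa=\kappa(n)\in(0,1)$ such that for large $R$:
\begin{enumerate}
\item $\|P-\Pi\|\le e^{-\kappa R}$ on $L^2(\tX\times\cX^j)$, for every congruence
cover $\tX$ and $j\ge0$, with $G$ acting diagonally;
\item $\mu(h^{-1}e^{\alpha'}mh')\ge ce^{-R}$ whenever $h,h'\in U$,
$m\in\mathrm O(n)$ and $|\alpha'-\alpha|\le1$.
\end{enumerate}
\end{lem}

\begin{proof}
The space $L^2_0(\tX\times\cX^j)$ is a sum of tensor products, each with a
mean-zero factor. So it has the $L^{2q}$ property. As $\nu$ is
$\mathrm O(n)$-invariant on both sides, $\|P-\Pi\|\le\Xi(e^\alpha)^{1/q}$. This
gives (1) with $\kappa=1/(7q)$.

For (2), restrict the integral to $y=h^{-1}y'$ with
$y'\in U\cap e^\alpha Ue^{-\alpha}$. Both arguments of $\nu$ then lie in its
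support. This set of $y'$ has measure $\gg e^{-|\alpha|}$, as it contains the
exponential of every trace zero matrix whose $(i,j)$ entries are at most
$c\min(1,e^{\alpha_i-\alpha_j})$ in size.
\end{proof}

\subsection{A Count in the Cusp}\

On a cover $\tX$ of degree $D$, the operator $P$ has kernel
$p(x,x')=D\sum_{g:\,xg=x'}\mu(g)$. We pull $\sys$ back to $\tX$.

\begin{lem}\label{lem:cusp}
For $V\ge1$,
$$\int_{\sys(x)\ge e^{-V}}\big(\|p(x,\cdot)\|_2^2+\|p(\cdot,x)\|_2^2\big)\,dx
\ll_R DV^{n}.$$
\end{lem}

\begin{proof}
Both functions have integral one, so each squared norm is at most the supremum.
This is $\ll_R D\,M(x)$, where $M(x)$ counts the elements of a fixed compact subset
of $G$ that preserve the lattice under $x$.

By reduction theory, that lattice is $\Z^nb\,g_0$, with $g_0$ bounded and $b$
diagonal, $b_i\gg b_{i+1}$. In these coordinates the Haar density is
$\prod_{i<j}b_j/b_i$. Now $M(x)$ is at most the number of integer matrices with
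$|\gamma_{ij}|\ll b_i/b_j$, which is $\ll\prod_{i<j}b_i/b_j$. The two products
cancel. Finally, $\sys(x)\ge e^{-V}$ forces $b_n\gg e^{-V}$, and hence
$|\log b_i|\ll V$ for all $i$.
\end{proof}

\subsection{Bounded Segments}\

The next lemma is a finite form of the theorem of Kleinbock and Margulis on
bounded orbits \cite{KM}. We prove it because we need uniformity in the direction.

\begin{lem}\label{lem:bdd}
For each $\varepsilon>0$ there is $\rho_0>0$ such that, for all diagonal $\lambda$
of trace zero,
$$\vol\{x\in\cX: xe^{s\lambda}\in\cX(\rho_0)\text{ for }0\le s\le1\}
\ge\rho_0e^{-\varepsilon|\lambda|}.$$
\end{lem}

\begin{proof}
By compactness, we may assume that $\lambda/|\lambda|$ lies in a neighborhood of a
fixed unit vector $\lambda_0$. Let $\mathcal N$ be the group of $v$ with
$e^{s\lambda_0}ve^{-s\lambda_0}\to1$ as $s\to+\infty$, and let
$\mathcal B\subset\mathcal N$ be a ball. Take a compact $C_0\subset\cX$ whose
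interior has measure above $1/2$, and put $C_1=C_0\{e^\beta:|\beta|\le1\}$.

Expanding horospheres equidistribute, uniformly over base points in a compact set
\cite[Proposition 2.2.1]{KM}. So we can fix a large $r\ge1/\varepsilon$ such that,
for every $x\in C_1$, at least half of the $v\in\mathcal B$ have
$xve^{r\lambda_0}\in C_0$. Take the neighborhood of $\lambda_0$ to have radius
$1/r$, and put $b=e^{r\lambda/|\lambda|}$. For the same $v$ we have $xvb\in C_1$.
Also $v-1\mapsto b(v-1)b^{-1}$ is a contraction by at least $1/2$.

Let $J=\lceil|\lambda|/r\rceil$, and choose $v_1,\dots,v_J$ independently and
uniformly in $\mathcal B$. With probability at least $2^{-J}$, we have
$xv_1b\cdots v_jb\in C_1$ for all $j\le J$. Set
$$v=v_1(bv_2b^{-1})\cdots(b^{J-1}v_Jb^{1-J}).$$
By the contraction, $v$ lies in a fixed compact set $\mathcal B'$, and
$vb^j\in v_1b\cdots v_jb\,\mathcal B'$. So with probability at least $2^{-J}$, the
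point $xv$ lies in the set $E$ of the statement, for a fixed small $\rho_0$. The
law of $v$ has density at most that of $v_1$. Hence
$\vol_{\mathcal N}\{v\in\mathcal B':xv\in E\}\gg2^{-J}$. Integrating over
$x\in C_1$ gives $\vol E\gg2^{-J}\gg e^{-\varepsilon|\lambda|}$. Now decrease
$\rho_0$.
\end{proof}

\subsection{Packets and Split Primes}\

\begin{lem}\label{lem:vol}
We have $\vol\cP_\cO\gg_\varepsilon|\disc\cO|^{1/2-\varepsilon}$, and
$\sys(x)\ge|\disc\cO|^{-1/(2n)}$ on $\cP_\cO$.
\end{lem}

\begin{proof}
By the class number formula for orders,
$$\vol\cP_\cO\asymp h_K\Reg_K\prod_p[\cO_{K,p}^\times:\cO_p^\times].$$
At a prime dividing $[\cO_K:\cO]$, the local index is at least
$(1-1/p)^n[\cO_{K,p}:\cO_p]$. Now apply the Brauer--Siegel theorem. For the second
claim, a nonzero element of $\mathfrak a$ has norm at least $N\mathfrak a$ in
size. So a nonzero vector $v\in x$ has $|v|^n\ge|N(v)|\ge|\disc\cO|^{-1/2}$.
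\end{proof}

\begin{lem}\label{lem:roots}
Let $L\le\Delta^{1/(12n^2)}$ be large, and let $\cL$ be a set of
$\lfloor\sqrt L\rfloor$ primes in $[L,2L]$. Let $N_f$ be the total number of roots
of $f$ modulo the primes of $\cL$. All but
$O(\Delta^{1/2}L^{-1/2}\log^n\Delta)$ unit polynomials with
$\Delta^{1/2}\le\cD(f)\le\Delta$ satisfy
\begin{equation}\label{eq:roots}
N_f\ge|\cL|/2,\qquad\text{and}\qquad\ell\nmid\disc f\ \text{ for all }\ell\in\cL.
\end{equation}
\end{lem}

\begin{proof}
Let $s_j$ be the sum of the $j$ largest entries of $\lambda$. The coefficient of
$X^{n-j}$ is $O(e^{s_j})$, and
\begin{equation}\label{eq:sj}
s_1+\dots+s_{n-1}=|\lambda|/2.
\end{equation}
The sequence $s_j$ is concave with $s_0=s_n=0$, so $s_j\ge|\lambda|/(2n^2)$ for
$0<j<n$. The free coefficients therefore lie in one of $O(\log^n\Delta)$ boxes, of
volume $O(\Delta^{1/2})$ and with all sides at least $L^3$.

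Fix a box and the constant term. A random point of the box is uniform modulo any
two primes of $\cL$, up to a factor $1+O(1/L)$. The discriminant equals $\pm n^n$
at the origin, so it is a nonzero polynomial modulo $\ell$, and vanishes with
probability $O(1/L)$. The numbers of roots modulo the primes of $\cL$ are at most
$n$, and have means $1+O(1/L)$ and covariances $O(1/L)$. Chebyshev's inequality
finishes the proof.
\end{proof}

\section{Construction of the Loops and the Variance Theorem}\label{sec:setup}

\subsection{Construction of the Loops}\

Fix $R$ and $\mu$ as in Lemma \ref{lem:mu}. Let $k\ge8$ and
$w=\lfloor k/2\rfloor$. A \emph{loop} in a cover $\tX$ of degree $D$ is a tuple
$\omega=(x;g_1,\dots,g_k)$ with $xg_1\cdots g_k=x$. Put $x_i=xg_1\cdots g_i$, and
read indices modulo $k$. Loops carry the measure
$$\int\phi\,d\omega:=D\int_{\tX}\int_{G^{k-1}}\ \sum_{g_k:\,x_{k-1}g_k=x}
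\phi(\omega)\,\mu(g_1)\cdots\mu(g_k)\,dg_1\cdots dg_{k-1}\,dx.$$
Integrating over loops in $\tX$ is the same as integrating over loops in $\cX$ and
summing over their closed lifts.

Let $\chi:\cX\to[0,1]$ be any measurable function. For a loop in $\cX$, put
$$F(\omega):=\chi(x_1)\cdots\chi(x_k).$$
A nonempty set $\Sigma\subset\Z/k\Z$ cuts the circle into arcs $[i,i')$, where
$i,i'$ are consecutive elements of $\Sigma$. A singleton gives one arc of length
$k$. Define
$$Z_\Sigma:=\prod_{[i,i')}\int_\cX\chi(y)\,\chi(yg_{i+1})\cdots
\chi(yg_{i+1}\cdots g_{i'-1})\,dy.$$
This depends only on the steps $g_1,\dots,g_k$. Following Step 4, we put
$$\Phi(\omega):=F(\omega)\,Z_{\{1,w+1\}}-Z_{\{1\}}\,Z_{\{w+1\}}.$$

An \emph{$\ell$-neighbor} of $\omega$ is a loop $(\ell^{-1/n}y;g_1,\dots,g_k)$,
where $y\subset x$ is a sublattice of index $\ell$ preserved by $g_1\cdots g_k$.
For a set $\cL$ of primes in $[L,2L]$, let
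$$S(\omega):=\sum_{\ell\in\cL}\ \sum_{\text{$\ell$-neighbors }\omega'}\Phi(\omega').$$

\subsection{Statement of the Variance Theorem}\

\begin{thm}\label{thm:var}
Let $\cK=\cX(e^{-kR})$. Uniformly in $\chi$, $k$, $L$ and $\cL$,
$$\int\bo_\cK(x)\,S(\omega)^2\,d\omega\ \ll_R\
3^k|\cL|^2\left(|\cL|^{-1}+L^{-\delta}+L^{2n}e^{-\kappa kR/2}\right).$$
\end{thm}

The factor $3^k$ will be harmless, because $R$ can be taken large.

\subsection{The Decomposition}\

Let $\cX_{\ell,\ell'}$ be the space of lattices with a chosen sublattice of index
$\ell$ and one of index $\ell'$. Let $\pi,\pi':\cX_{\ell,\ell'}\to\cX$ give these
sublattices, rescaled. Expanding the square, the integral in Theorem
\ref{thm:var} is $\sum_{\ell,\ell'}I(\ell,\ell')$, where
$$I(\ell,\ell'):=\int\bo_\cK(x)\,\Phi(\pi\omega)\,\Phi(\pi'\omega)\,d\omega$$
is taken over loops in $\cX_{\ell,\ell'}$.

Fix $\ell\ne\ell'$. Then $\tX=\cX_{\ell,\ell'}$ is a congruence cover of degree
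$D\ll L^{2n}$. Multiplying out, we get
$I(\ell,\ell')=\sum_{e,e'\in\{0,1\}}(-1)^{e+e'}I_{e,e'}$, where
$$I_{e,e'}=\int\bo_\cK(x)\,F(\pi\omega)^eF(\pi'\omega)^{e'}
\prod_{r=1}^jZ_{\Sigma_r}\,d\omega.$$
Here $j=4-e-e'$, and each $\Sigma_r$ is a nonempty subset of $\{1,w+1\}$.

We give each factor $Z_{\Sigma_r}$ its own coordinate $y_r\in\cX$, and work on
$L^2(\tX\times\cX^j)$. Let $W$ be multiplication by
$$W(x,y)=\chi(\pi x)^e\,\chi(\pi'x)^{e'}\,\chi(y_1)\cdots\chi(y_j).$$
For $i=1,w+1$, let $E_i$ integrate out those $y_r$ with $i\in\Sigma_r$. It commutes
with the action of $G$. Put
$$A:=\bo_\cK W E_1(PW)^wE_{w+1},\qquad B:=W(PW)^{k-w-2}.$$
The factors $P$ in the product $PAPB$ stand for the steps $k,1,2,\dots,k-1$, in
this order. Formally, $I_{e,e'}$ is the trace of this product. We now make that
precise.

Let $\xi=(x,g_1,\dots,g_w)$, with probability measure
$d\xi=dx\prod\mu(g_i)\,dg_i$. Every $y_r$ is integrated out at least once in $A$,
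so
\begin{equation}\label{eq:A}
A\phi(x,y)=\int_{G^w}\mathsf a_\xi(y)\int_{\cX^j}\mathsf b_\xi(y')\,
\phi(x_w,y')\,dy'\ \prod_{i=1}^w\mu(g_i)\,dg_i,
\end{equation}
with $0\le\mathsf a_\xi,\mathsf b_\xi\le1$. Explicitly, $\mathsf a_\xi$ contains
the factor $\bo_\cK(x)\prod_{i=0}^w\chi(\pi x_i)^e\chi(\pi'x_i)^{e'}$, and the
$r$-th coordinate contributes as follows:
$$\begin{array}{c|c|c}
\Sigma_r&\text{to }\mathsf a_\xi&\text{to }\mathsf b_\xi\\\hline
\{1\}&\chi(y_r)&\prod_{i=1}^w\chi\big(y_r'(g_{i+1}\cdots g_w)^{-1}\big)\\
\{1,w+1\}&\chi(y_r)&\text{the integral of the entry above}\\
\{w+1\}&\prod_{i=0}^w\chi(y_rg_1\cdots g_i)&1
\end{array}$$
Absorbing the steps $k$ and $w+1$, define
\begin{align*}
\varphi_\xi(x',y)&:=D\sum_{g:\,x'g=x}\mu(g)\,\mathsf a_\xi(yg),\\
\psi_\xi(x',y)&:=D\sum_{g:\,x_wg=x'}\mu(g)\,\mathsf b_\xi(yg^{-1}).
\end{align*}
These are at most $p(x',x)$ and $p(x_w,x')$. Moreover $\varphi_\xi=0$ unless
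$\sys(x)\ge e^{-kR}$, in which case $\sys(x_w)\ge e^{-O_R(k)}$. Each of $x$ and
$x_w$ is uniformly distributed, so Lemma \ref{lem:cusp} gives
\begin{equation}\label{eq:nuc}
\int\|\varphi_\xi\|_2\|\psi_\xi\|_2\,d\xi\ll_R L^{2n}k^n.
\end{equation}
For a bounded operator $B'$, we may therefore set
$$\tau(B'):=\int\langle B'\varphi_\xi,\psi_\xi\rangle\,d\xi.$$

\begin{lem}\label{lem:tau}
We have $I_{e,e'}=\tau(B)$. If $B'$ has rank at most one, then
$\tau(B')=\tr(PAPB')$.
\end{lem}

\begin{proof}
By \eqref{eq:unfold},
$$\langle\phi,\psi_\xi\rangle=\int\mathsf b_\xi(y)\,P\phi(x_w,y)\,dy,\qquad
\langle\varphi_\xi,\phi'\rangle=\int\mathsf a_\xi(y)\,P^*\phi'(x,y)\,dy.$$
Multiply these and integrate over $\xi$. By \eqref{eq:A} the result is
$\langle PAP\phi,\phi'\rangle$, which proves the second claim.

Next take $\phi=B\varphi_\xi$ in the first formula. This shows that $\tau(B)$ is
the integral against $d\omega$ of
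$$\int_{\cX^j}\mathsf b_\xi(y)\prod_{i=w+1}^{k-1}W(x_i,\,yg_{w+1}\cdots g_i)\
\mathsf a_\xi(yg_{w+1}\cdots g_k)\,dy.$$
By the table, the integral over $y_r$ is $Z_{\Sigma_r}$. The remaining factors give
$\bo_\cK(x)F(\pi\omega)^eF(\pi'\omega)^{e'}$.
\end{proof}

For $\Sigma'\subset\{1,\dots,w\}$, obtain $A_{\Sigma'}$ from $A$ by replacing $P$
with $\Pi$ at the steps in $\Sigma'$. Obtain $A^\flat$ by replacing every $P$ with
$P-\Pi$. Then $A^\flat=\sum_{\Sigma'}(-1)^{|\Sigma'|}A_{\Sigma'}$. Define
$B_{\Sigma''}$, for $\Sigma''\subset\{w+2,\dots,k-1\}$, and $B^\flat$ in the same
way. If $\Sigma''\neq\emptyset$, then $B_{\Sigma''}$ has rank at most one. So Lemma
\ref{lem:tau} gives
$$I_{e,e'}=\mathcal M_{e,e'}+\mathcal E_{e,e'},$$
where
\begin{align*}
\mathcal M_{e,e'}&:=\sum_{\Sigma',\Sigma''\ne\emptyset}
(-1)^{|\Sigma'|+|\Sigma''|}\tr(PA_{\Sigma'}PB_{\Sigma''}),\\
\mathcal E_{e,e'}&:=\tau(B^\flat)-\sum_{\Sigma''\ne\emptyset}
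(-1)^{|\Sigma''|}\tr(PA^\flat PB_{\Sigma''}).
\end{align*}

\section{Main Term Analysis}\label{sec:main}

The four main terms cancel.

\begin{prop}\label{prop:main}
We have $\sum_{e,e'}(-1)^{e+e'}\mathcal M_{e,e'}\ll k2^kL^{-\delta}$.
\end{prop}

\begin{proof}
Fix nonempty $\Sigma',\Sigma''$ and put $\Sigma=\Sigma'\cup\Sigma''$. In
$\tr(PA_{\Sigma'}PB_{\Sigma''})$, write each remaining $P$ as an average of
translations, and fix the steps $g_i$. All the operators then factor over the
coordinates, and so does the trace. The coordinate $y_r$ contributes
$Z_{\Sigma\cup\Sigma_r}$.

The coordinate in $\tX$ contributes one factor for each arc of $\Sigma$, of the
form
$$\int_{\tX}\phi_0(x)\,\phi(\pi x)^e\phi(\pi'x)^{e'}dx
=\int_\cX\phi_0\cdot T_\ell(\phi^e)\cdot T_{\ell'}(\phi^{e'}).$$
Here $\phi$ is the integrand for that arc in $Z_\Sigma$. The function $\phi_0$ is a
translate of $\bo_\cK$ on the arc containing $k$, and is $1$ on the others. All
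these functions take values in $[0,1]$. By \eqref{eq:Hecke}, the last integral is
$\int\phi_0\int\phi^e\int\phi^{e'}+O(L^{-\delta})$. Hence
$$\tr(PA_{\Sigma'}PB_{\Sigma''})=\vol(\cK)\int_{G^k}\Psi_e\Psi_{e'}
\prod\mu(g_i)\,dg_i+O(kL^{-\delta}),$$
where
$$\Psi_1=Z_\Sigma\,Z_{\Sigma\cup\{1,w+1\}},\qquad
\Psi_0=Z_{\Sigma\cup\{1\}}\,Z_{\Sigma\cup\{w+1\}}.$$

We claim that $\Psi_0=\Psi_1$. This is clear if $1\in\Sigma$. Otherwise $1$ and
$w+1$ lie in different arcs of $\Sigma$, because $\Sigma'$ and $\Sigma''$ are
nonempty. Adding a point to $\Sigma$ changes only the factor of the arc containing
it, and the claim follows. So the integral does not depend on $e,e'$, and drops out
of the alternating sum. There are fewer than $2^k$ choices of $\Sigma$.
\end{proof}

\section{Error Term Analysis}\label{sec:err}

\begin{prop}\label{prop:err}
Put $\mathcal R=2^kk^nL^{2n}e^{-\kappa kR/2}$. Then
$\mathcal E_{e,e'}\ll_R\mathcal R$, and $I(\ell,\ell)\ll_R1+\mathcal R$.
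\end{prop}

\begin{proof}
The operators $W$, $E_i$, $P$, $\Pi$ and $\bo_\cK$ are contractions. So Lemma
\ref{lem:mu}(1) gives
$$\|A^\flat\|\le e^{-\kappa Rw},\qquad\|B^\flat\|\le e^{-\kappa R(k-w-2)}.$$
The term $\tau(B^\flat)$ is bounded using \eqref{eq:nuc}. Each other term of
$\mathcal E_{e,e'}$ is the trace of an operator of rank at most one and norm at
most $\|A^\flat\|$. This proves the first bound.

The space $\cX_{\ell,\ell}$ is a union of two congruence covers, according to
whether the two sublattices coincide, because $\SL_n(\mathbb F_\ell)$ is doubly
transitive on hyperplanes. On each cover, the loops based over $\cK$ have mass
$$\int\bo_\cK(x)\,\langle P^{k-2}p(\cdot,x),\,p(x,\cdot)\rangle\,dx
\le1+O_R\big(L^{2n}k^ne^{-\kappa Rk}\big),$$
by Lemmas \ref{lem:mu}(1) and \ref{lem:cusp}. Since $|\Phi|\le1$, the second bound
follows.
\end{proof}

Summing Propositions \ref{prop:main} and \ref{prop:err} over $\ell,\ell'\in\cL$
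proves Theorem \ref{thm:var}.

\section{Proof of Theorem \ref{thm:packet}}\label{sec:packet}

\subsection{The Loops Near a Packet}\

Let $f$ be a unit polynomial with root $u=e^\lambda m$, let $\cO\ni u$, and suppose
that $|\lambda/k-\alpha|\le1$. Put $a=e^{\lambda/k}$. For $x\in\cP_\cO$ and
$\mathbf h=(h_0,\dots,h_{k-1})\in U^k$, let $\omega(x,\mathbf h)$ be the loop based
at $xh_0$ with steps
$$g_i=h_{i-1}^{-1}ah_i\quad(1\le i<k),\qquad g_k=h_{k-1}^{-1}amh_0.$$
The product of the steps is $h_0^{-1}uh_0$, so this is a loop. Let $\Omega_f$ be
the set of loops in $\cX$ for which $g_1\cdots g_k$ has characteristic polynomial
$f$. Let $\mathbb E$ denote the average over $\cP_\cO\times U^k$.

\begin{lem}\label{lem:mass}
For $\phi\ge0$,
$$\int_{\Omega_f}\phi\,d\omega\ \ge\ c^ke^{-kR}\,\vol(\cP_\cO)\
\mathbb E\,\phi(\omega(x,\mathbf h)).$$
\end{lem}

\begin{proof}
Parametrize a loop by $g_1,\dots,g_{k-1}$ and the pair $(x_0,\gamma)$, where
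$\gamma=g_1\cdots g_k$ fixes $x_0$. The group $G$ acts on such pairs by
$(x_0,\gamma)y=(x_0y,y^{-1}\gamma y)$. On each orbit, $dx_0$ times counting measure
unfolds to the measure induced by $dg$.

The centralizer of $u$ in $G$ is $H$. So the pairs $(x,u)$ with $x\in\cP_\cO$ have
stabilizer $\cO^\times$, and different $H$-orbits in $\cP_\cO$ give different
$G$-orbits of pairs. For $\psi\ge0$,
$$\int_U\int_{\cO^\times\backslash H}\psi(th_0)\,dt\,dh_0\ \le\
\vol_H(H\cap UU^{-1})\int_{\cO^\times\backslash G}\psi(y)\,dy.$$
For fixed $h_0$, the map $(h_1,\dots,h_{k-1})\mapsto(g_1,\dots,g_{k-1})$ is
injective and preserves Haar measure. Finally, each $\mu(g_i)$ is at least
$ce^{-R}$, by Lemma \ref{lem:mu}(2).
\end{proof}

\subsection{Choice of Parameters}\

Set
$$\beta=\frac{\kappa}{100n^3},\qquad\eta=\frac{\beta\delta}4,\qquad
L=\Delta^\beta,\qquad k=\Big\lceil\frac{\log\Delta}R\Big\rceil.$$
With $c$ as in Lemma \ref{lem:mass}, fix $R$ so large that Lemma \ref{lem:mu}
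applies and $(3/c)^k\ll\Delta^\eta$. None of these choices involves $\varepsilon$.
Take $\cL$ as in Lemma \ref{lem:roots}. Theorem \ref{thm:var} becomes
\begin{equation}\label{eq:var}
\int\bo_\cK\,S^2\,d\omega\ll3^k|\cL|^2\Delta^{-4\eta}.
\end{equation}
We may assume that $\varepsilon\le\eta$ and that $\Delta$ is large. Take $\rho_0$
from Lemma \ref{lem:bdd} with exponent $\varepsilon/8$, and put
$$\chi=\bo_{\cX(\rho_0/2)},\qquad\rho=\rho_0e^{-R}/4.$$

\subsection{Counting the Exceptions}\

Call $f$ \emph{bad} if $\cD(f)\le\Delta$ and the conclusion of the theorem fails
for some order $\cO$. Then $\cD(f)\gg|\disc\cO|\ge\Delta^{1-\eta}$, so
$R/2\le|\lambda/k|\le R$. Splitting into $O_R(1)$ cases, we may assume that
$|\lambda/k-\alpha|\le1$ for one fixed $\alpha$. By Lemma \ref{lem:roots}, we may
also assume \eqref{eq:roots}.

Consider the loops $\omega(x,\mathbf h)$ attached to such an $f$ and $\cO$. They
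are based in $\cK$, by Lemma \ref{lem:vol}. We make three observations.

First, for $\ell\in\cL$ we have $x/\ell x\cong\mathbb F_\ell[X]/(f)$. So the
$u$-invariant sublattices of index $\ell$ are the $\mathfrak lx$, where
$\mathfrak l=(\ell,u-z)$ and $z$ is a root of $f$ modulo $\ell$. These ideals are
invertible, since $\ell\nmid\disc\cO$. Thus $\omega(x,\mathbf h)$ has exactly $N_f$
neighbors, namely the loops $\omega(\ell^{-1/n}\mathfrak lx,\mathbf h)$. Each map
$x\mapsto\ell^{-1/n}\mathfrak lx$ is a measure preserving bijection of $\cP_\cO$.

Second, if $F(\omega(x,\mathbf h))\ne0$, then $\sys(xa^i)\ge\rho_0/4$ for
$0\le i<k$, so $x$ is $\rho$-low. As $f$ is bad,
$\mathbb E F<\Delta^{-\varepsilon}$.

Third, for $0\le l<k$, the product $g_{i+1}\cdots g_{i+l}$ is $h_i^{-1}a^lh_{i+l}$
or $h_i^{-1}a^lmh_{i+l}$. So the integrand of $Z_{\{i\}}$ equals $1$ whenever
$yh_i^{-1}$ lies in the set of Lemma \ref{lem:bdd}. Hence
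$$Z_{\{1\}}Z_{\{w+1\}}\ge\rho_0^2\Delta^{-\varepsilon/4}\ge2\Delta^{-\varepsilon/2}.$$

Since $Z_{\{1,w+1\}}\le1$, these observations give
$$\mathbb E\,S\le N_f(\Delta^{-\varepsilon}-2\Delta^{-\varepsilon/2})
\le-\tfrac12|\cL|\Delta^{-\varepsilon/2}.$$
So $\mathbb E\,S^2\gg|\cL|^2\Delta^{-\eta}$. By Lemma \ref{lem:vol},
$\vol\cP_\cO\gg\Delta^{1/2-\eta}$. Lemma \ref{lem:mass} now yields
$$\int_{\Omega_f}\bo_\cK\,S^2\,d\omega\gg c^k|\cL|^2\Delta^{-1/2-2\eta}.$$
The sets $\Omega_f$ are disjoint. Comparing with \eqref{eq:var}, the number of such
$f$ is $\ll(3/c)^k\Delta^{1/2-2\eta}\ll\Delta^{1/2-\eta}$. \qed

\section{Proof of the Main Theorems}\label{sec:pf}

\subsection{Proof of Theorem \ref{thm:2}}\

The polynomials in question have Mahler measure $O(N)$. This measure is
multiplicative, and there are $O(M^{d-1})$ monic integer polynomials of degree $d$,
constant term $\pm1$ and measure at most $M$. So only $O(N^{n-2}\log N)$ of our
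polynomials are reducible. For the others, each $e^{s_j}$ is at most the Mahler
measure. By \eqref{eq:sj}, $\cD(f)\le\Delta$ for some $\Delta\asymp N^{2n-2}$.

The discriminant has degree $2n-2$ in the $n-1$ free coefficients, since the square
of their product occurs in it. Fix an integer vector at which the top degree part
is nonzero, and cover the integer points of the box by $O(N^{n-2})$ lines in that
direction. On each line, $|\disc f|<\Delta^{1-\eta}$ holds only within
$O(N^{1-\eta})$ of one of $2n-2$ complex roots. This excludes $O(N^{n-1-\eta})$
polynomials.

Apply Theorem \ref{thm:packet} with $\cO=\Z[u]$ and $\varepsilon=\eta$. For all but
$O(N^{n-1-\eta})$ polynomials, we get a $\rho$-low point $x=\Z^ng$. Then
$\gamma=gug^{-1}$ lies in $\GL_n(\Z)$, has characteristic polynomial $f$, and has
the axis $s\mapsto ge^{s\lambda}\mathrm O(n)$. \qed

\subsection{Proof of Theorem \ref{thm:1}}\

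Let $K\in\cF_n(T)$. A fundamental unit $u$ generates $K$, since $K$ is not CM. We
may choose it, positive when $n=3$, so that $\lambda/\Reg_K$ is
$$(1,-1),\qquad(1,-\tfrac12,-\tfrac12),\qquad
(\tfrac12,\tfrac12,-\tfrac12,-\tfrac12)$$
for $n=2,3,4$. Its polynomial has $\cD(f)=e^{n\Reg_K}\le\Delta:=e^{nT}$, and has the
form
\begin{equation}\label{eq:polys}
\begin{gathered}
X^2-yX\pm1,\qquad X^3-yX^2+zX-1,\\
X^4+z_1X^3+yX^2+z_2X+1,
\end{gathered}
\end{equation}
with $y\ll e^T$ and $z,z_i\ll e^{T/2}$. This box contains $\asymp\Delta^{1/2}$
polynomials.

\begin{lem}\label{lem:count}
For large $T$, we have $|\cF_n(T)|\asymp\Delta^{1/2}$.
\end{lem}

\begin{proof}
We have just seen the upper bound. It also shows that the regulators are bounded
away from zero.

For the lower bound, take $e^T/4\le y\le e^T/2$ and $|z|,|z_i|\le\sqrt y$ in
\eqref{eq:polys}. The quadratic has a root $y+O(1)$. So does the cubic, whose
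discriminant $y^2z^2+18yz-4y^3-4z^3-27$ is negative. The quartic equals
$X^2(X^2+z_1X+y/2)+(yX^2/2+z_2X+1)$, so it has no real root, and its largest roots
have $|u|^2=y+O(1)$. In each case, no proper set of roots closed under complex
conjugation has product $\pm1$. So $f$ is irreducible.

We obtain $\gg\Delta^{1/2}$ units with $e^{n(T-2)}\le\cD(f)\le e^{nT}$, and a non-CM
field contains $O(1)$ of them. If $n=4$ and the field is CM, then $u\bar u$ is a
real quadratic unit of size at most $e^T$, and $u/\bar u$ is a root of unity. This
leaves $O(e^T)=o(\Delta^{1/2})$ possibilities for $u$.
\end{proof}

It remains to see that the maximal order is usually large enough for Theorem
\ref{thm:packet}. For $n=4$ the large primes form a borderline case of the kind met
by Hooley \cite{Hoo}. We settle it using the fact that there are $O(V)$ fields of
degree at most $4$ with $|D_K|\le V$ \cite{DH,Bha}.

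\begin{lem}\label{lem:index}
All but $o(\Delta^{1/2})$ fields in $\cF_n(T)$ have $|D_K|\ge\Delta^{1-\eta}$.
\end{lem}

\begin{proof}
Write $z$ for the coefficients other than $y$, and $d_z(y)=\disc f$. This
polynomial in $y$ has degree $n$ and leading coefficient $1$, $-4$ or $16$.

Its discriminant $r(z)$ is not identically zero. This is clear for $n=2$, and for
$n=3$ we have $d_0=-4y^3-27$. For $n=4$ and $z=(0,1)$,
$$d_z=16y^4-4y^3-128y^2+144y+229\equiv y^4+2y^3+y^2+1\pmod3.$$
This has no root in $\mathbb F_3$, while its derivative is $y^3-y$, so it is
separable. We discard the $o(\Delta^{1/2})$ polynomials with $r(z)=0$.

Fix $z$, and take $y$ at random from its interval of length $\asymp e^T$. Each of
the following holds with probability $1-o(1)$.

(a) \emph{We have $|d_z(y)|\ge\Delta^{1-\eta/2}$.} Otherwise $y$ is within
$e^{(1-\eta/2)T}$ of a complex root of $d_z$.

(b) \emph{The part of $d_z(y)$ made of primes $p\le e^{\sqrt T}$ is at most
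$\exp(T^{3/4})$.} Let $y_i$ be the roots of $d_z$ in $\overline\Q_p$. The integers
$y$ with $\max_iv_p(y-y_i)>j-1$ lie in at most $n$ classes modulo $p^j$. Also
$v_p(d_z(y))\ll T$ when $d_z(y)\ne0$. So the mean of $v_p(d_z(y))$ over such $y$ is
$O(1/p+Te^{-T})$. The logarithm of the part in question thus has mean $O(\sqrt T)$,
and Markov's inequality applies.

(c) \emph{No prime $e^{\sqrt T}<p\le e^T\sqrt T$ has $p^2\mid d_z(y)$.} If
$p\nmid r(z)$, then $d_z$ has at most $n$ roots modulo $p^2$, so the probability is
$O(p^{-2}+e^{-T})$. There are $O(e^T/\sqrt T)$ primes in the range, so these terms
sum to $O(T^{-1/2})$. There are $O(T)$ primes dividing $r(z)$, and each contributes
$O(p^{-1}+e^{-T})$.

Now let $K$ be a field whose polynomial satisfies (a)--(c). Write
$\disc f=I^2D_K$. If $I$ has a prime factor above $e^T\sqrt T$, then
$|D_K|\ll e^{(n-2)T}/T\le\Delta^{1/2}/T$, because $n\le4$. There are
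$O(\Delta^{1/2}/T)$ such fields. Otherwise $I^2\le\exp(T^{3/4})$, and (a) gives the
claim.
\end{proof}

Apply Theorem \ref{thm:packet} with $\cO=\cO_K$ and with $\varepsilon/4$ in place
of $\varepsilon$. In rank one, every element of $H$ is $e^{s\lambda}$ times an
orthogonal matrix. So the whole $H$-orbit of a $\rho$-low point lies in
$\cX(\rho)$. By Lemmas \ref{lem:count} and \ref{lem:index}, almost every
$K\in\cF_n(T)$ has at least $\Delta^{-\varepsilon/4}h_K$ low-lying classes. For
these fields, Lemma \ref{lem:vol} gives $h_K\gg\Delta^{1/2-\eta}/T$, so
$h_K\ge\Delta^{1/4}$ for large $T$. This proves Theorem \ref{thm:1}. \qed

\appendix
\section{Proof of Theorem \ref{thm:none}}

The point is that $2$ splits into principal ideals, which gives every orbit a
second direction of invariance. Let
$$\cX_2=\SL_2(\Z[\tfrac12])\backslash\big(\SL_2(\R)\times\SL_2(\Q_2)\big).$$
Let $\varpi:\cX_2\to\cX$ be the quotient by $\SL_2(\Z_2)$, a proper map. The group
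$\R\times\Z$ acts on $\cX_2$ through $a_s=\mathrm{diag}(e^s,e^{-s})$ and
$\mathrm{diag}(2^j,2^{-j})$. Let $\mathcal Z$ be the compact set of points whose
whole orbit lies in $\varpi^{-1}\cX(\rho)$.

We first note that $a_1$ has topological entropy zero on $\mathcal Z$. Otherwise
the variational principle gives an $a_1$-invariant measure of positive entropy.
Average it over large boxes in $\R\times\Z$. Entropy is upper semicontinuous here
(see \cite[\S4]{EK}), so a limit is an invariant measure of positive entropy. But
the only ergodic $(\R\times\Z)$-invariant probability measure with positive entropy
for $a_1$ is Haar measure \cite[Corollary 3.2]{EK}, by Lindenstrauss's theorem
\cite{Lin}. This is not compactly supported.

Suppose that $K=\Q(\sqrt{t^2-8})$ has a low-lying class $\mathfrak a$. Take a
lattice $x_t=\Z^2g_\infty$ on its orbit, with $g_\infty\in\SL_2(\R)$. This
identifies $\mathfrak a$ with $\Z^2$. The totally positive element
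$\vartheta=(t+\sqrt{t^2-8})/2$ has norm $2$, and $2$ splits because $t$ is odd. So
$\mathfrak a\otimes\Z_2$ is a direct sum of two eigenlines for $\cO_K$. Choose
$g_2\in\SL_2(\Z_2)$ carrying them to the coordinate axes.

Multiplication by $\vartheta/\bar\vartheta$ is an element
$\gamma\in\SL_2(\Z[\frac12])$, and
$$\gamma g_\infty=g_\infty a_{s_0},\qquad
\gamma g_2=g_2\,\mathrm{diag}(\zeta,\zeta^{-1}),\qquad v_2(\zeta)=\pm1.$$
So the whole $(\R\times\Z)$-orbit of $(g_\infty,g_2)$ projects to the geodesic
through $x_t$. Hence $x_t\in\varpi(\mathcal Z)$.

It remains to separate the points $x_t$. Suppose that $x_ta_s$ and $x_{t'}a_s$ are
within a small fixed distance for all integers $|s|\le J$. Then $x_{t'}=x_tg$, with
$g$ within $O(e^{-2J})$ of a bounded diagonal matrix of determinant one. Write the
form $v_1v_2$ in a bounded basis of $x_t$, and in the corresponding basis of
$x_{t'}$. We get $Q/\sqrt{t^2-8}$ and $Q'/\sqrt{t'^2-8}$, where $Q,Q'$ are primitive
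integral forms of discriminants $t^2-8$ and $t'^2-8$. These normalized forms are
bounded, and differ by $O(e^{-2J})$.

So the cross product of the coefficient vectors of $Q$ and $Q'$ is an integer
vector of size $O(N^2e^{-2J})$. For a suitable $J=\log N+O(1)$ it vanishes, whence
$Q=\pm Q'$ and $t=t'$. The points $x_t$ are therefore separated by the flow within
this time. As the entropy is zero, there are $O(N^\varepsilon)$ of them. \qed

\begin{thebibliography}{ELMV09}

\bibitem[Bha05]{Bha} M. Bhargava. The density of discriminants of quartic rings and
fields. \emph{Ann. of Math.} 162 (2005), 1031--1063.

\bibitem[BK17]{BK2} J. Bourgain and A. Kontorovich. Beyond expansion II: low-lying
fundamental geodesics. \emph{J. Eur. Math. Soc.} 19 (2017). arXiv:1406.1366.

\bibitem[BK18]{BK4} J. Bourgain and A. Kontorovich. Beyond expansion IV: traces of
thin semigroups. \emph{Discrete Anal.} 2018:6.

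\bibitem[BK19]{BK3} J. Bourgain and A. Kontorovich. Beyond expansion III: reciprocal
geodesics. \emph{Duke Math. J.} 168 (2019). arXiv:1610.07260.

\bibitem[CHH88]{CHH} M. Cowling, U. Haagerup and R. Howe. Almost $L^2$ matrix
coefficients. \emph{J. Reine Angew. Math.} 387 (1988), 97--110.

\bibitem[COU01]{COU} L. Clozel, H. Oh and E. Ullmo. Hecke operators and
equidistribution of Hecke points. \emph{Invent. Math.} 144 (2001), 327--351.

\bibitem[Cow79]{Cow} M. Cowling. Sur les coefficients des repr\'esentations unitaires
des groupes de Lie simples. \emph{Lecture Notes in Math.} 739 (1979), 132--178.

\bibitem[Dei02]{Dei} A. Deitmar. Class numbers of orders in cubic fields.
\emph{J. Number Theory} 95 (2002).

\bibitem[DFI97]{DFI} W. Duke, J. Friedlander and H. Iwaniec. Bilinear forms with
Kloosterman fractions. \emph{Invent. Math.} 128 (1997), 23--43.

\bibitem[DH71]{DH} H. Davenport and H. Heilbronn. On the density of discriminants of
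cubic fields II. \emph{Proc. Roy. Soc. London A} 322 (1971), 405--420.

\bibitem[DP07]{DP} A. Deitmar and M. Pavey. Class numbers of orders in complex
quartic fields. \emph{Math. Ann.} 338 (2007).

\bibitem[EK07]{EK} M. Einsiedler and D. Kleinbock. Measure rigidity and $p$-adic
Littlewood-type problems. \emph{Compos. Math.} 143 (2007). arXiv:math/0506514.

\bibitem[ELMV09]{ELMV} M. Einsiedler, E. Lindenstrauss, Ph. Michel and A. Venkatesh.
Distribution of periodic torus orbits on homogeneous spaces. \emph{Duke Math. J.}
148 (2009), 119--174.

\bibitem[Est31]{Est} T. Estermann. Einige S\"atze \"uber quadratfreie Zahlen.
\emph{Math. Ann.} 105 (1931), 653--662.

\bibitem[Hoo67]{Hoo} C. Hooley. On the power free values of polynomials.
\emph{Mathematika} 14 (1967), 21--26.

\bibitem[KM96]{KM} D. Kleinbock and G. Margulis. Bounded orbits of nonquasiunipotent
flows on homogeneous spaces. \emph{Amer. Math. Soc. Transl.} 171 (1996), 141--172.

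\bibitem[KZ22]{KZ} A. Kontorovich and X. Zhang. On length sets of subarithmetic
hyperbolic manifolds. arXiv:2201.10955.

\bibitem[Lin06]{Lin} E. Lindenstrauss. Invariant measures and arithmetic quantum
unique ergodicity. \emph{Ann. of Math.} 163 (2006), 165--219.

\bibitem[Lin68]{Linnik} Yu. V. Linnik. \emph{Ergodic Properties of Algebraic Fields}.
Springer, 1968.

\bibitem[McK19]{McK} K. McKeon. Low-lying geodesics in an arithmetic hyperbolic
three-manifold. arXiv:1907.03350.

\bibitem[McM09]{McM} C. McMullen. Uniformly Diophantine numbers in a fixed real
quadratic field. \emph{Compos. Math.} 145 (2009), 827--844.

\bibitem[Sar82]{Sar} P. Sarnak. Class numbers of indefinite binary quadratic forms.
\emph{J. Number Theory} 15 (1982), 229--247.

\bibitem[Sel65]{Sel} A. Selberg. On the estimation of Fourier coefficients of modular
forms. \emph{Proc. Sympos. Pure Math.} 8 (1965), 1--15.

\bibitem[Shk26]{Shk} I. D. Shkredov. On some results of Korobov and Larcher and
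Zaremba's conjecture. arXiv:2603.14116.

\bibitem[Zha26]{Zha} X. Zhang. Expansion in $\SL_2(\Z/q\Z)$ and Zaremba's conjecture.
arXiv:2605.02518.

\end{thebibliography}
\end{document}
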